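\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bM{\mathbb{M}}
\newcommand\bD{\mathbb{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cB{\mathcal{B}}
\newcommand\med{\operatorname{lim\,med}}

\begin{document}

\title[Stochastic flows via pathwise uniqueness]
{Existence of stochastic flows for It\^o's equations via pathwise uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an It\^o equation with pathwise uniqueness, whose coefficients
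are continuous or whose diffusion is nondegenerate, generates a stochastic flow.
One nonanticipating Borel functional of the Wiener path gives all solutions and
satisfies the flow identity for all times, starting points and paths. The proof
uses approximations which converge uniformly with respect to the time at which
they are restarted. It also shows that parabolic SPDEs with general
multiplicative noise generate measurable random dynamical systems, and that
every consistent Feller family of $n$-point motions comes from a Borel flow
without exceptional sets.
\end{abstract}

\maketitle

\section{Introduction}

The question studied here can be seen on two simple equations. The first is the
system
\begin{equation}\label{ex1}
dx=y\,dt+|x|^{1/2}\,dw^1,\qquad dy=-x\,dt+|y|^{1/2}\,dw^2 .
\end{equation}
The second is the stochastic heat equation
\begin{equation}\label{ex2}
du=\Delta u\,dt+\sum_k g_k(u)\,dw^k
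\end{equation}
in a bounded domain, with zero boundary values and a Lipschitz function
$g:\bR\to\ell_2$. Both have a unique strong solution for every starting time $s$
and initial value $x$, by Yamada and Watanabe \cite{YW} and by Krylov and
Rozovskii \cite{KR}. Denote it by $\varphi_{s,t}(x,w)$. Uniqueness implies that
for $s\le t\le u$
\begin{equation}\label{flow}
\varphi_{t,u}(\varphi_{s,t}(x,w),w)=\varphi_{s,u}(x,w)
\end{equation}
for almost all $w$, but the exceptional set depends on the times and on $x$. For
an ordinary differential equation uniqueness gives \eqref{flow} with no
exceptions, and this is what makes the equation a dynamical system. Can the
solutions of a stochastic equation be chosen, measurably in all arguments, so
that \eqref{flow} holds identically?

Much is known to follow from pathwise uniqueness. It gives strong solutions
\cite{YW}, and Kallenberg \cite{Ka} showed that they can be represented by one
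Borel function of the initial value and the Wiener path. Gy\"ongy and Krylov
\cite{GK} proved that it gives the convergence of Euler's approximations, and
their method also gives continuous dependence on the data in probability; see
also Kaneko and Nakao \cite{KN}. These results determine the solution from each
point up to a null set, and do not control the union of the null sets.

The usual way to \eqref{flow} is to prove that the solution has a version
continuous in $x$. This was done for Lipschitz coefficients (see Kunita
\cite{Ku}) and for nondegenerate equations with singular drift (see Flandoli,
Gubinelli and Priola \cite{FGP} and, for a recent result, Luo and Zhao
\cite{LZ}). Another way is path-by-path uniqueness in the sense of Davie
\cite{Dav}. Once the exceptional set is independent of $x$, the perfection
theorems of Arnold and Scheutzow \cite{AS} and of Kager and Scheutzow \cite{KS}
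remove its dependence on time. However, a continuous version need not exist. It
can fail for smooth bounded coefficients in the plane (Li and Scheutzow
\cite{LS}) and for linear delay equations (Mohammed \cite{Mo}). For equations
like \eqref{ex2} the generation of a random dynamical system in the sense of
\cite{Ar} is an old problem, see Flandoli \cite{Fl}. It has been treated for
additive and linear noise by changes of variables, and for sufficiently smooth
coefficients by rough paths (see, for instance, \cite{HN}).

The same question arises for flows which are given only by their $n$-point
motions, and there it goes back to Darling \cite{Da}. For every consistent Feller
family Le Jan and Raimond \cite{LR} constructed a flow satisfying \eqref{flow}
almost surely for fixed times and points. Measurable versions satisfying
\eqref{flow} identically were obtained by Riabov \cite{Ri} for coalescing flows on
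the line, and by Raimond and Riabov \cite{RR} for classes of flows on metric
graphs. As far as we know, the general case has remained open.

We show that the answer is positive in all these settings. For It\^o's equations
with continuous coefficients, or with nondegenerate diffusion, pathwise
uniqueness and a Lyapunov condition give a nonanticipating Borel flow
(Theorem \ref{thm ito}). A universally measurable version is available for
arbitrary Borel coefficients (Theorem \ref{thm borel}). For a general noise with
independent increments we need only continuity in probability and a mild
compactness condition (Theorems \ref{thm general} and \ref{thm wiener}). This
covers \eqref{ex1}, \eqref{ex2} and all consistent Feller families. The maps we
obtain are only measurable in $x$; by the examples above, continuity cannot be
expected in this generality.

The difficulty is already present along one trajectory. It passes through a
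continuum of points $(t,x(t))$, and the rule which produces its future from
$x(t)$ and $w$ has to be right at all of them. Uniqueness takes care of stopping
times, but not of other times, and Burdzy and Kaspi \cite{BK} showed that
solutions can indeed bifurcate at exceptional times. We get around this with the
following inequality.

\begin{lemma}\label{lem doob}
Let $(\cF_t)_{s\le t<r}$ be a filtration, $\eta$ a bounded random variable with
values in $\ell_2$, $\Gamma$ a random vector in $\bR^N$, and $q$ a bounded,
strictly positive probability density on $\bR^N$. Let $m_t(g)$ be measurable in
$(t,g,\omega)$, and suppose that for each $g\in\bR^N$ it is an almost surely
right continuous version of
$$
E\big(\eta\,q(g-\Gamma)\mid\cF_t\big)\big/E\big(q(g-\Gamma)\mid\cF_t\big).
$$
Then for any $A\in\cF_s$ and any bounded $\cF_s\otimes\cB(\bR^N)$-measurable
$c=c(\omega,g)$
$$
EI_A\sup_{s\le t<r}\Big|\int m_t(g)q(g-\Gamma)\,dg-\eta\Big|^2
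\le 9\,EI_A\int|\eta-c(g)|^2q(g-\Gamma)\,dg .
$$
\end{lemma}

To prove this, fix $g$ and put $dQ_g=q(g-\Gamma)\,dP$. By Bayes' formula $m_t(g)$
is the conditional expectation of $\eta$ given $\cF_t$ under $Q_g$. Hence
$I_A(m_t(g)-c(g))$ is a $Q_g$-martingale, and Doob's inequality gives
$$
\big\|I_A\sup_t|m_t(g)-\eta|\,\big\|_{L_2(Q_g)}\le
3\|I_A(\eta-c(g))\|_{L_2(Q_g)} .
$$
Now square, integrate in $g$ and use Jensen's inequality for the probability
measure $q(g-\Gamma)\,dg$. The suprema are universally measurable, so Fubini's
theorem applies.

We take for $\eta$ a future value of the solution, and for $g$ a slightly
perturbed measurement of finitely many functionals $\Gamma$ of the noise. The
prediction $m_t(g)$ then depends on the trajectory only through its position at
time $t$. If the measurement is fine enough, it nearly determines $\eta$. By the
lemma the predictions made at \emph{all} times $t$ are then simultaneously close
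to $\eta$, and their limit is the rule we are looking for. The martingales
$m_t(g)$ are familiar from initial enlargement of filtrations (Jacod \cite{Ja}),
and they are related to Knight's prediction process \cite{Kn}. To make the rule
stationary we average over time shifts, as is customary in perfection theorems
\cite{AS}.

Section \ref{sec results} contains the statements and two corollaries. The main
estimate is derived in Section \ref{sec estimate}. The two general theorems are
proved in Section \ref{sec general}, and the theorems on It\^o's equations in
Sections \ref{sec ito} and \ref{sec borel}.

\section{Formulation of the results}\label{sec results}

Let $D$ be a domain in $\bR^d$, and let $b$ and $\sigma$ be Borel functions on
$\bR_+\times D$ with values in $\bR^d$ and $\bR^{d\times d_1}$. We consider
\begin{equation}\label{sde}
dx(t)=b(t,x(t))\,dt+\sigma(t,x(t))\,dw(t),
\end{equation}
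where $w$ is a $d_1$-dimensional Wiener process. Solutions are continuous adapted
processes which stay in $D$. We add to $D$ an isolated point $\partial$ and write
$\theta_sw=w(s+\cdot)-w(s)$.

\begin{definition}\label{def flow}
A \emph{nonanticipating flow} is a function
$\varphi_{s,t}(x,w)\in D\cup\{\partial\}$ of $0\le s\le t$,
$x\in D\cup\{\partial\}$ and $w\in C(\bR_+,\bR^{d_1})$, which has the following
properties for \emph{all} values of its arguments:

(a) $\varphi_{s,s}(x,w)=x$, $\varphi_{s,t}(\partial,w)=\partial$, and \eqref{flow}
holds;

(b) $\varphi_{s,t}(x,w)$ depends on $w$ only through $w(r)-w(s)$, $s\le r\le t$;

(c) if $\varphi_{s,t}(x,w)\in D$, then $\varphi_{s,r}(x,w)$ is continuous in
$r\in[s,t]$.

The flow \emph{solves \eqref{sde} from $(s,x)$} if, for a Wiener process $w$, the
process $\varphi_{s,t}(x,w)$, $t\ge s$, almost surely never equals $\partial$ and
satisfies \eqref{sde}.
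\end{definition}

Put $L=\partial_t+b_iD_i+\frac12(\sigma\sigma^*)_{ij}D_{ij}$. Our first theorem
uses the following conditions, which are modelled on those of \cite{GK}.

\smallskip
(I) The coefficients are bounded on compact subsets of $\bR_+\times D$. There are
a locally integrable $M(t)\ge0$ and a nonnegative $V\in C^{1,2}(\bR_+\times D)$
such that $LV\le M(t)V$ and all the sets $\{(t,x):t\le R,\ V(t,x)\le R\}$ are
compact subsets of $\bR_+\times D$.

(II) Either $b$ and $\sigma$ are continuous in $x$, or $\sigma\sigma^*$ is
uniformly positive definite on compact subsets of $\bR_+\times D$.

(III) Pathwise uniqueness holds for every starting point
$(s,x)\in\bR_+\times D$.
\smallskip

For $D=\bR^d$ condition (I) holds if the coefficients have linear growth.

\begin{theorem}\label{thm ito}
Under (I)--(III) there is a Borel nonanticipating flow which solves \eqref{sde}
from every $(s,x)$. It can be chosen with the following additional properties.

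(1) Let $x(t)$, $t\ge\tau$, be a solution on any stochastic basis, where $\tau$
is a finite stopping time. Then almost surely
$$
x(t)=\varphi_{s,t}(x(s),w)\quad\text{for all }\tau\le s\le t .
$$

(2) If $b$ and $\sigma$ do not depend on $t$, then
$\varphi_{s,t}(x,w)=\varphi_{0,t-s}(x,\theta_sw)$ identically.

(3) If $\sigma$ is constant, then whenever $\varphi_{s,t}(x,w)\in D$,
$$
\varphi_{s,t}(x,w)=x+\int_s^tb(r,\varphi_{s,r}(x,w))\,dr+\sigma(w(t)-w(s)).
$$
\end{theorem}

By (1) a solution can be restarted at any random time, even one depending on the
future. For a given $w$ some starting points may be sent to $\partial$. For any
fixed measure on $\bR_+\times D$ they almost surely form a null set.

If we give up Borel measurability, no regularity of the coefficients is needed.

\begin{theorem}\label{thm borel}
Let $D=\bR^d$ and let $b,\sigma$ be arbitrary Borel functions. Suppose that for
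every $(s,x)$ equation \eqref{sde} has a solution on some stochastic basis, and
that (III) holds. Let $\mu$ be a probability measure on $\bR_+\times\bR^d$. Then
there is a universally measurable nonanticipating flow which solves \eqref{sde}
from $\mu$-almost every $(s,x)$, and also from every $(s,x)$ for which the measure
$\int_s^\infty P((t,x(t))\in\cdot\,)\,dt$ is absolutely continuous with respect
to $\mu$.

Under the continuum hypothesis there is a universally measurable nonanticipating
flow which solves \eqref{sde} from every $(s,x)$.
\end{theorem}

We do not know whether the last assertion holds without a set-theoretic
hypothesis. That hypothesis is used nowhere else in the paper.

We turn to general flows. By a \emph{noise} we mean a standard Borel probability
space $(\Omega,\cF,P)$ with a Borel action $(\theta_t)_{t\in\bR}$ preserving $P$,
and two independent $\sigma$-fields $\cF_0,\cF^+\subset\cF$, the past and the
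future. We require that they contain the null sets of $\cF$, that
$\cF_t:=\theta_t^{-1}\cF_0$ increases in $t$, and that $\theta_t^{-1}\cF^+$
decreases. The \emph{Wiener noise} is the space of continuous paths
$w=(w^1,w^2,\dots)$ on $\bR$, $w(0)=0$, with finitely or countably many
components. It carries the Wiener measure, and $\cF_0$, $\cF^+$ are generated by
the null sets and the increments before and after time $0$, respectively.

Let $\bM$ be a Polish space and $\bD$ the Skorokhod space of c\`adl\`ag paths
$\bR_+\to\bM$. We fix a homeomorphic embedding $f=(f^1,f^2,\dots)$ of $\bM$ into
the unit ball of $\ell_2$.

\begin{assumption}\label{ass}
We are given a noise and a $\cB(\bM)\otimes\cF^+$-measurable map
$X:\bM\times\Omega\to\bD$ with $X_0(x,\omega)=x$, such that:

(i) for any $x\in\bM$ and $s,t\ge0$ the variable $X_t(x)$ is $\cF_t$-measurable
and
$$
X_{s+t}(x,\omega)=X_t(X_s(x,\omega),\theta_s\omega)\quad\text{(a.s.)};
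$$

(ii) $X_t(x)$ is continuous in probability with respect to $(t,x)$;

(iii) there is a $\sigma$-compact set $S\subset\bM$ such that, for every $x$, we
have $P(X_t(x)\in S)=1$ for almost all $t>0$.
\end{assumption}

Condition (iii) is void if $\bM$ is locally compact.

\begin{theorem}\label{thm general}
Under Assumption \ref{ass} there is a Borel map
$\varphi:\bR_+\times\bM\times\Omega\to\bM$ such that for all $s,t\ge0$, $x\in\bM$
and $\omega\in\Omega$
\begin{equation}\label{cocycle}
\varphi_0(x,\omega)=x,\qquad
\varphi_{s+t}(x,\omega)=\varphi_t(\varphi_s(x,\omega),\theta_s\omega),
\end{equation}
and for every $\cF_0$-measurable $\bM$-valued $\xi$
\begin{equation}\label{version}
P\big(\varphi_t(\xi,\omega)=X_t(\xi,\omega)\text{ for all }t\ge0\big)=1 .
\end{equation}
\end{theorem}

Thus $\varphi$ is a measurable random dynamical system on $\bM$ itself. At
exceptional points $\varphi_t$ may use the noise outside $[0,t]$. For the Wiener
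noise this can be avoided at the cost of adding the point $\partial$.

\begin{theorem}\label{thm wiener}
Let Assumption \ref{ass} hold for the Wiener noise, and let $X$ have continuous
paths. Then there is a Borel map $\varphi$ satisfying \eqref{cocycle} on
$\bM\cup\{\partial\}$, with $\varphi_t(\partial,w)=\partial$, and satisfying
\eqref{version}. For all $t,x,w$ the value $\varphi_t(x,w)$ depends on $w$ only
through $w|_{[0,t]}$, and if $\varphi_t(x,w)\in\bM$, then $\varphi_r(x,w)$ is
continuous in $r\in[0,t]$.
\end{theorem}

The joint measurability in Assumption \ref{ass} is not a restriction.

\begin{lemma}\label{lem version}
For each $x$ let $X(x)$ be an $\cF^+$-measurable random c\`adl\`ag (continuous)
path starting at $x$, and let (ii) hold. Then $X$ has a
$\cB(\bM)\otimes\cF^+$-measurable version with c\`adl\`ag (continuous) paths and
$X_0(x,\omega)=x$. For any such version and any $\cF_s$-measurable $\xi_n\to\xi$
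we have $X_t(\xi_n,\theta_s\omega)\to X_t(\xi,\theta_s\omega)$ in probability.
\end{lemma}

\begin{proof}
The map $\iota:\gamma\mapsto f(\gamma_\cdot)$ is a Borel injection of the path
space into $L_2(e^{-r}dr;\ell_2)$. By the Lusin--Souslin theorem
\cite[15.2]{Ke} its image and its inverse are Borel. By (ii) there are Borel maps
$\pi_k:\bM\to\bM$ with countable ranges such that
$E\|\iota X(\pi_kx)-\iota X(x)\|\le2^{-k}$. Take
$\iota^{-1}\lim_k\iota X(\pi_kx)$ where this is defined and starts at $x$, and the
constant path elsewhere. The last assertion follows from (ii) by conditioning
on $\cF_s$.
\end{proof}

For the first application let $U$ be a separable reflexive Banach space, densely
and \emph{compactly} embedded in a separable Hilbert space $H$. Consider
\begin{equation}\label{spde}
du=A(u)\,dt+\sum_kB_k(u)\,dw^k ,
\end{equation}
where $A:U\to U^*$ is hemicontinuous and $B:U\to\ell_2(H)$ is Borel. Suppose that
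for some $p\ge2$, $K$, $\lambda>0$ and all $u,v\in U$
$$
2\langle A(u)-A(v),u-v\rangle+|B(u)-B(v)|^2\le K|u-v|_H^2,
$$
$$
2\langle A(u),u\rangle+|B(u)|^2\le K(1+|u|^2_H)-\lambda|u|_U^p,\qquad
|A(u)|_{U^*}\le K(1+|u|_U^{p-1}).
$$
Equation \eqref{ex2} is an example.

\begin{corollary}\label{cor spde}
The conclusions of Theorems \ref{thm general} and \ref{thm wiener} hold for the
solutions of \eqref{spde}, with $\bM=H$.
\end{corollary}

\begin{proof}
By \cite{KR}, for each $x\in H$ there is a unique solution $X(x)$. It is
continuous in $H$ and belongs to $U$ for almost all $(t,\omega)$. Any two
solutions satisfy $E|u_t-v_t|_H^2\le e^{K(t-s)}E|u_s-v_s|_H^2$. This gives (ii).
It also gives (i), if we compare $X_{s+t}(x)$ with $X_t(\xi_n,\theta_sw)$ for
discrete approximations $\xi_n$ of $X_s(x)$ and use Lemma \ref{lem version}.
Closed balls of $U$ are compact in $H$, so (iii) holds with $S=U$.
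\end{proof}

For the second application let $\bM$ be locally compact, and let $P^{(n)}_t$ be
conservative Feller semigroups on $\bM^n$, $n\ge1$. We call them
\emph{consistent} if any $k$ distinct coordinates of the $n$-point motion, taken
in any order, form the $k$-point motion, and the two-point motion started on the
diagonal stays there.

\begin{corollary}\label{cor feller}
For every consistent Feller family there are a noise and a Borel map $\varphi$
satisfying \eqref{cocycle} identically, such that
$(\varphi_t(x_1),\dots,\varphi_t(x_n))$ is a Markov process with semigroup
$P^{(n)}_t$ for any $x_1,\dots,x_n$. The families
$(\varphi_{t-s}(x,\theta_s\omega))_{x\in\bM}$ corresponding to nonoverlapping
intervals $[s,t]$ are independent.
\end{corollary}

\begin{proof}
Given finitely many pairs $(s,x)\in\bR\times\bM$, introduce a particle at $x$ at
time $s$, and between these times let the particles present perform the $n$-point
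motion. By consistency and Kolmogorov's theorem this defines a family
$X_{s,t}(x)$, $s\le t$, which is stationary and has independent increments. Let
$\cF_t$ be generated by the variables with terminal time at most $t$, and $\cF^+$
by those with $s\ge0$. For $\rho(x,y)=|f(x)-f(y)|$ and $s\le s'\le t$,
\begin{equation}\label{two}
E\big(\rho(X_{s,t}(x),X_{s',t}(y))\mid\cF_{s'}\big)
=P^{(2)}_{t-s'}\rho\,(X_{s,s'}(x),y).
\end{equation}
The function $P^{(2)}_t\rho(x,y)$ is jointly continuous and vanishes on the
diagonal. Since the one-point motion is stochastically continuous, it follows that
$X_{s,t}(x)$ is continuous in probability in $(s,t,x)$.

Hence the time shifts act continuously on a separable probability algebra. By
Mackey's theorem \cite{Ma} such an action is induced by a Borel action on a
standard Borel space, so we have a noise. Take c\`adl\`ag versions of
$X_{0,\cdot}(x)$ and apply Lemma \ref{lem version}. Condition (i) follows from
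\eqref{two}, with $y$ replaced by discrete approximations of $X_{s,s'}(x)$. Now
Theorem \ref{thm general} applies.
\end{proof}

\section{An estimate uniform in the time of restart}\label{sec estimate}

In this section Assumption \ref{ass} is in force, and $E'$ denotes integration in
$\omega'$ with respect to $P$. By independence, for bounded
$\cF_t\otimes\cF^+$-measurable $h$,
\begin{equation}\label{freeze}
E\big(h(\omega,\theta_t\omega)\mid\cF_t\big)=E'h(\omega,\omega').
\end{equation}
Let $\xi$ be $\cF_s$-measurable and put $x_t=X_{t-s}(\xi,\theta_s\omega)$. This
process is adapted, as one sees by approximating $\xi$ by discrete variables. Both
sides of the identity in (i) are $\cB(\bM)\otimes\cF^+$-measurable, so by
\eqref{freeze}
\begin{equation}\label{restart}
x_r=X_{r-t}(x_t,\theta_t\omega)\quad\text{(a.s.)},\qquad s\le t\le r .
\end{equation}
The operators $\eta\mapsto\eta\circ\theta_v$ form a measurable unitary group on a
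separable Hilbert space, and such a group is strongly continuous. Therefore
\begin{equation}\label{eta}
\eta(x,r,v):=f(X_r(x,\theta_v\omega))
\end{equation}
is a continuous function of $(x,r,v)$ with values in $L_2(\Omega;\ell_2)$.

\begin{definition}
An \emph{observation} is a Borel map $\Gamma:\Omega\to\bR^N$ together with a Borel
function $\Gamma_t(\omega,\omega')$ on $\bR\times\Omega^2$, such that:

(a) for each $t$ the function $\Gamma_t$ is $\cF_t\otimes\cF^+$-measurable and
$\Gamma(\omega)=\Gamma_t(\omega,\theta_t\omega)$ (a.s.);

(b) for each $\omega$ the map $t\mapsto\Gamma_t(\omega,\cdot)$ is right continuous
in probability.
\end{definition}

We use one of the following two sequences of observations $\Gamma^n$.

\emph{General noise.} For $s<r$, $x\in\bM$ and $l\ge1$ the variable
$\Gamma=f^l(X_{r-s}(x,\theta_s\omega))$ is an observation, with
$$
\Gamma_t(\omega,\omega')=
\begin{cases}
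f^l(X_{r-s}(x,\theta_{s-t}\omega')),& t<s,\\
f^l(X_{r-t}(X_{t-s}(x,\theta_s\omega),\omega')),& s\le t<r,\\
\Gamma(\omega),& t\ge r .
\end{cases}
$$
Here (a) follows from \eqref{restart}, and (b) from the continuity of \eqref{eta}
and the right continuity of paths. Enumerate these variables for all $l$, rational
$s,r$, and $x$ in a countable dense set. Let $\Gamma^n$ consist of the first $n$
of them.

\emph{Wiener noise.} Let $\Gamma^n$ consist of the increments $w^l(a')-w^l(a)$,
$l\le n$, over the dyadic intervals $[a,a']\subset[-n,n]$ of length $2^{-n}$. The
corresponding component of $\Gamma^n_t(w,w')$ is
\begin{equation}\label{splice}
w^l(a'\wedge t)-w^l(a\wedge t)+w'^{\,l}((a'-t)_+)-w'^{\,l}((a-t)_+).
\end{equation}

In both cases let $q_n$ be the centered Gaussian density with covariance
$4^{-n}I$ on the space where $\Gamma^n$ takes values. For
$\eta\in L_2(\Omega;\ell_2)$ set
$$
e_n(\eta)=\inf_c\Big(E\int|\eta-c(g)|^2q_n(g-\Gamma^n)\,dg\Big)^{1/2},
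$$
the infimum being taken over bounded Borel functions $c(g)$.

\begin{lemma}\label{lem approx}
We have $e_n(\eta(x,r,v))\to0$, uniformly on compact sets of $(x,r,v)$. For the
Wiener noise $e_n(\eta)\to0$ for every $\eta\in L_2(\Omega;\ell_2)$.
\end{lemma}

\begin{proof}
If $g$ has density $q_n(g-\Gamma^n)$, then for fixed $m$ one can recover
$\Gamma^m$ from $g$ with an error tending to zero in probability as $n\to\infty$.
Indeed, each component of $\Gamma^m$ is a sum of at most $2^n$ components of
$\Gamma^n$, so the error has variance at most $2^{-n}$. Hence $e_n(\eta)\to0$ if
$\eta$ is a bounded continuous function of some $\Gamma^m$. The $L_2$-closure of
the set of such $\eta$ contains all the variables \eqref{eta}, by their
continuity. For the Wiener noise it is the whole space. It remains to note that
the functions $e_n$ are $1$-Lipschitz.
\end{proof}

Now we define the approximations. For $t<r$ and $y\in\bM$ put
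$$
m^n_{t,r}(y,g,\omega)=
\frac{E'\big[f(X_{r-t}(y,\omega'))\,q_n(g-\Gamma^n_t(\omega,\omega'))\big]}
{E'q_n(g-\Gamma^n_t(\omega,\omega'))},
$$
$$
\Psi^n_{t,r}(y,\omega)=\int m^n_{t,r}(y,g,\omega)\,q_n(g-\Gamma^n(\omega))\,dg ,
$$
and for $r>0$ put
$$
\Phi^n_r(y,\omega)=\int_0^1\Psi^n_{u,u+r}(y,\theta_{-u}\omega)\,du .
$$
These Borel functions are defined everywhere and take values in the unit ball of
$\ell_2$. The quantity $\Phi^n_r(y,\omega)$ approximates $f(X_r(y,\omega))$. For a
path $\gamma$ the largest error over all times of restart is
$$
\Delta^n_r(\gamma,\omega)=\sup_{0\le t<r}
\big|\Phi^n_{r-t}(\gamma_t,\theta_t\omega)-f(\gamma_r)\big| .
$$

\begin{proposition}\label{prop main}
The function $\Delta^n_r(\gamma,\omega)$ is Borel on
$(0,\infty)\times\bD\times\Omega$. For any compact $K\subset\bM$ and $T<\infty$,
\begin{equation}\label{main}
\lim_{n\to\infty}\ \sup_{r\le T}\ \sup_\xi\
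EI_{\xi\in K}\,\Delta^n_r(X(\xi,\omega),\omega)=0,
\end{equation}
where $\xi$ runs over all $\cF_0$-measurable $\bM$-valued random variables.
\end{proposition}

\begin{proof}
The substitution $u=t+v$ gives
\begin{equation}\label{shift}
\Phi^n_{r-t}(\gamma_t,\theta_t\omega)=
\int_{-t}^{1-t}\Psi^n_{t+v,r+v}(\gamma_t,\theta_{-v}\omega)\,dv .
\end{equation}
By (ii) and property (b) of observations, $m^n_{t+v,r+v}(\gamma_t,g,\omega)$ is
right continuous in $t<r$ for all $v,g,\omega$ and $\gamma\in\bD$. By dominated
convergence so is \eqref{shift}. Hence the supremum defining $\Delta^n_r$ can be
taken over rational $t$, and $\Delta^n$ is Borel. Also, by \eqref{shift},
\begin{equation}\label{average}
\Delta^n_r(\gamma,\omega)\le\int_{-r}^1\sup_{0\le t<r}
\big|\Psi^n_{t+v,r+v}(\gamma_t,\theta_{-v}\omega)-f(\gamma_r)\big|\,dv .
\end{equation}

Take $\gamma=X(\xi,\omega)$, fix $v$, and replace $\omega$ by $\theta_v\omega$,
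which does not change expectations. Then $\xi$ becomes the $\cF_v$-measurable
variable $\xi'=\xi\circ\theta_v$, and $\gamma_t$ becomes $x_{t+v}$, where
$x_t=X_{t-v}(\xi',\theta_v\omega)$. Put $\eta=f(x_{r+v})$. By \eqref{freeze},
\eqref{restart} and property (a) of observations, for $v\le t<r+v$,
\begin{equation}\label{bayes}
m^n_{t,r+v}(x_t,g,\omega)=
\frac{E(\eta\,q_n(g-\Gamma^n)\mid\cF_t)}{E(q_n(g-\Gamma^n)\mid\cF_t)}
\quad\text{(a.s.)}.
\end{equation}
So Lemma \ref{lem doob} applies. The expectation of $I_{\xi\in K}$ times the
integrand in \eqref{average} is therefore at most
\begin{equation}\label{bound}
3\Big(EI_{\xi'\in K}\int|\eta-c(g)|^2q_n(g-\Gamma^n)\,dg\Big)^{1/2}
\end{equation}
for any bounded $\cF_v\otimes\cB(\bR^N)$-measurable $c$.

Fix $\varepsilon>0$. By (ii) we can split $K$ into Borel sets $B_1,\dots,B_k$ and
find points $y_i$ such that
$$
E|f(X_r(y))-f(X_r(y_i))|^2\le\varepsilon^2\quad\text{for } y\in B_i,\ r\le T .
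$$
By \eqref{freeze}, $I_{\xi'\in K}\eta$ is within $\varepsilon$ in $L_2$ of
$\sum_iI_{\xi'\in B_i}\eta(y_i,r,v)$. Take $c=\sum_iI_{\xi'\in B_i}c_i(g)$ and
optimize over the $c_i$. This shows that the infimum of \eqref{bound} does not
exceed $3\varepsilon+3\sum_ie_n(\eta(y_i,r,v))$. Hence the expectation in
\eqref{main} is at most
$$
3(T+1)\Big(\varepsilon+\sum_{i=1}^k\ \sup_{r\le T,\ -T\le v\le1}
e_n(\eta(y_i,r,v))\Big).
$$
This does not depend on $\xi$ or $r$, and Lemma \ref{lem approx} finishes the
proof.
\end{proof}

\begin{lemma}\label{lem causal}
For the Wiener noise $\Phi^n_r(y,w)$ depends on $w$ only through
$w|_{[0,r+2^{-n}]}$.
\end{lemma}

\begin{proof}
In the definition of $\Psi^n_{t,r}$ substitute $g=\Gamma^n(w)+z$. Then $w$ enters
only through $\Gamma^n(w)-\Gamma^n_t(w,w')$. By \eqref{splice}, the component of
this vector corresponding to $[a,a']$ involves $w$ only through
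$w^l(a'\vee t)-w^l(a\vee t)$.

The density $q_n$ is a product over the components. The factors with $a\ge r$ are
independent, as functions of $w'$, of the remaining factors and of
$X_{r-t}(y,w')$ taken together. So they cancel in the ratio defining $m^n$. Thus
$\Psi^n_{t,r}$ uses only the increments of $w$ on $[t,r+2^{-n}]$, and the
assertion follows from the definition of $\Phi^n$.
\end{proof}

\section{Proof of Theorems \ref{thm general} and \ref{thm wiener}}
\label{sec general}

Write $S$ as the union of compact sets $K_1\subset K_2\subset\cdots$. By
Proposition \ref{prop main}, after passing to a subsequence and renumbering, we
may assume that
\begin{equation}\label{fast}
EI_{\xi\in K_n}\Delta^n_r(X(\xi,\omega),\omega)\le2^{-n}
\end{equation}
for all $r\le n$ and all $\cF_0$-measurable $\xi$. Relation \eqref{main} and
Lemma \ref{lem causal} remain true.

For Theorem \ref{thm general} we use the first sequence of observations and put
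$\bar X_r=f(X_r)$. For Theorem \ref{thm wiener} we use the second sequence and put
$\bar X_r(y,w)=E'f(X_r(y,\tilde w))$, where $\tilde w$ has the increments of $w$ on
$[0,r]$ and those of $w'$ elsewhere. In both cases
$\bar X_r(\xi,\omega)=f(X_r(\xi,\omega))$ almost surely for $\cF_0$-measurable
$\xi$. Define the Borel function
$$
\Phi_r(y,\omega)=
\begin{cases}\lim_n\Phi^n_r(y,\omega)&\text{if the limit exists},\\
\bar X_r(y,\omega)&\text{otherwise}.\end{cases}
$$

\begin{definition}\label{def arc}
Let $0<u\le\infty$. A c\`adl\`ag path $\gamma:[0,u)\to\bM$ is an
\emph{$\omega$-arc} of length $u$ if

($\alpha$) $f(\gamma_r)=\Phi_r(\gamma_0,\omega)$ for almost all $r<u$;

($\beta$) for every $t\in(0,u)$ we have
$\lim_n\Delta^n_r(\gamma_{t+\cdot},\theta_t\omega)=0$ for almost all $r<u-t$.
\end{definition}

\begin{lemma}\label{lem arcs}
(a) Two $\omega$-arcs with the same starting point coincide on their common
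interval of definition.

(b) A path on $[0,u)$ is an $\omega$-arc if and only if its restrictions to all
$[0,v)$, $v<u$, are $\omega$-arcs. If $\gamma$ is an $\omega$-arc and $t<u$, then
$\gamma_{t+\cdot}$ is a $\theta_t\omega$-arc.

(c) The set of $(\gamma,\omega,u)$ such that $\gamma\in\bD$ and $\gamma|_{[0,u)}$
is an $\omega$-arc is Borel.

(d) For every $\cF_0$-measurable $\xi$ the path $X(\xi,\omega)$ is almost surely
an $\omega$-arc of infinite length.

(e) In the setting of Theorem \ref{thm wiener}, whether a path is a $w$-arc of
length $u$ depends on $w$ only through $w|_{[0,u]}$.
\end{lemma}

\begin{proof}
Assertion (a) follows from ($\alpha$) and right continuity. The first part of (b)
is clear, because $\Delta^n_r$ involves the path only on $[0,r]$. Next,
($\beta$) implies that $\Phi^n_r(\gamma_t,\theta_t\omega)\to f(\gamma_{t+r})$ for
almost all $r$. This is ($\alpha$) for the shifted path, and ($\beta$) is
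obviously inherited.

For $t<t'<t+r$ we have
$$
\Delta^n_{r-(t'-t)}(\gamma_{t'+\cdot},\theta_{t'}\omega)\le
\Delta^n_r(\gamma_{t+\cdot},\theta_t\omega).
$$
So it suffices to check ($\beta$) along any sequence $t\downarrow0$. With
Proposition \ref{prop main} this gives (c). Assertion (e) follows from
Lemma \ref{lem causal} and the choice of $\bar X$.

To prove (d), note that the law of $\xi$ is tight. By \eqref{main},
$\Phi^n_r(\xi,\omega)\to f(X_r(\xi,\omega))$ in probability for each $r$. Hence
$\Phi_r(\xi,\omega)=f(X_r(\xi,\omega))$ almost surely, whichever line of the
definition of $\Phi_r$ applies. Fubini's theorem gives ($\alpha$).

If $\xi\in S$ almost surely, then \eqref{fast} implies that, for almost all
$(r,\omega)$,
$$
\sum_nI_{\xi\in K_n,\,r\le n}\,\Delta^n_r(X(\xi,\omega),\omega)<\infty,
\quad\text{so that}\quad \Delta^n_r(X(\xi,\omega),\omega)\to0 .
$$
For general $\xi$, by (iii), \eqref{freeze} and Fubini's theorem, there is a
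sequence of times $t\downarrow0$ at which $X_t(\xi)\in S$ almost surely. For such
$t$ the variable $\xi'=X_t(\xi)\circ\theta_{-t}$ is $\cF_0$-measurable, and by
\eqref{restart}
$$
X_{t+\cdot}(\xi,\omega)=X(\xi'(\theta_t\omega),\theta_t\omega)\quad\text{(a.s.)}.
$$
Applying the previous assertion to $\xi'$, we get ($\beta$) at these times. This
proves (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm general}]
Let $G$ be the set of $(y,\omega)$ for which there is an $\omega$-arc
$\gamma(y,\omega)$ of infinite length starting at $y$. By (a) and (c) of
Lemma \ref{lem arcs} and the Lusin--Souslin theorem, $G$ is a Borel set and
$\gamma$ is a Borel map on $G$. Fix $y_0\in\bM$ and put
$$
\Omega_0=\{\omega:\ (y_0,\theta_{-a}\omega)\in G\text{ for almost all }a\in\bR\}.
$$
This set is Borel and invariant under all $\theta_t$. By (d) it has probability
one. A Borel set whose sections have positive measure admits a Borel
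uniformization \cite[18.7]{Ke}. So there is a Borel function $a(\omega)\in(0,1)$
with $(y_0,\theta_{-a(\omega)}\omega)\in G$ on $\Omega_0$. By (b), the path
$$
\zeta_t(\omega)=\gamma_{a(\omega)+t}(y_0,\theta_{-a(\omega)}\omega),\qquad t\ge0,
$$
is an $\omega$-arc of infinite length. Put $\varphi_0(y,\omega)=y$, and for $t>0$
$$
\varphi_t(y,\omega)=
\begin{cases}
\gamma_t(y,\omega),&\omega\in\Omega_0,\ (y,\omega)\in G,\\
\zeta_t(\omega),&\omega\in\Omega_0,\ (y,\omega)\notin G,\\
y,&\omega\notin\Omega_0 .
\end{cases}
$$
If $\omega\in\Omega_0$ and $s>0$, then by (b) the path
$\varphi_{s+\cdot}(y,\omega)$ is a $\theta_s\omega$-arc of infinite length. By (a)
it equals $\varphi_\cdot(\varphi_s(y,\omega),\theta_s\omega)$. In the remaining
cases \eqref{cocycle} is trivial. Finally, \eqref{version} follows from (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm wiener}]
We cannot use the set $G$, since it depends on the whole future. Instead we join
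arcs together. A continuous path on $[0,u]$, $u<\infty$, is a \emph{$w$-link} if
$u=0$ or its restriction to $[0,u)$ is a $w$-arc. A continuous path $\gamma$ on
$[0,u]$ is a \emph{$w$-chain} if there is a finite partition
$0=u_0<\dots<u_k=u$ such that, for each $i$, the path $\gamma_{u_i+\cdot}$ on
$[0,u_{i+1}-u_i]$ is a $\theta_{u_i}w$-link. Concatenations of chains are chains.
By Lemma \ref{lem arcs}(b), so are initial segments and shifted terminal segments
of chains.

Two $w$-chains with the same starting point agree on their common interval.
Otherwise, by continuity, there would be a last time $t$ up to which they agree.
Right after $t$ both follow $\theta_tw$-arcs from the same point, which
contradicts (a).

Define $\varphi_u(y,w)=\gamma_u$ if there is a $w$-chain $\gamma$ of length $u$
starting at $y$, and $\varphi_u(y,w)=\partial$ otherwise. A $w$-chain of length
$s+t$ from $y$ exists if and only if there are a $w$-chain of length $s$ from $y$
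and a $\theta_sw$-chain of length $t$ from its endpoint. This proves
\eqref{cocycle}. The continuity of trajectories holds by construction,
nonanticipation follows from (e), and \eqref{version} follows from (d).

It remains to show that $\varphi$ is Borel. Let $\Lambda$ be the set of $(y,w,u)$
for which there is a $w$-link of length $u$ starting at $y$. Identify links with
continuous paths that are constant after time $u$. By (a), (c) and the
Lusin--Souslin theorem, $\Lambda$ is Borel and so is the endpoint $z(y,w,u)$ of
the link. The $u$-sections of $\Lambda$ are intervals containing $0$. Therefore
their right endpoint $\ell=\ell(y,w)$ is Borel.

Consider the following procedure. If $(y,w,u)\in\Lambda$, stop and return
$z(y,w,u)$. If not, but $\ell>0$ and $(y,w,\ell)\in\Lambda$, repeat the procedure
with
$$
(z(y,w,\ell),\ \theta_\ell w,\ u-\ell)
$$
in place of $(y,w,u)$. In all other cases return nothing. Every step is Borel, and
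any value returned is the endpoint of a chain.

Conversely, let $\gamma$ be a chain of length $u$ with $k$ links, and suppose that
$(y,w,u)\notin\Lambda$. Then $0<u_1\le\ell\le u$. Every link from $y$ of length
less than $\ell$ is an initial segment of $\gamma$. By (b), $\gamma|_{[0,\ell]}$
is a link, and the rest of $\gamma$ is a chain with at most $k-1$ links. By
induction the procedure returns $\gamma_u$ in at most $k$ steps. Hence $\varphi$
is Borel.
\end{proof}

\begin{remark}\label{rem side}
The last proof used only the properties listed in Lemma \ref{lem arcs}. So we may
add to Definition \ref{def arc} any condition which preserves (b)--(e).
\end{remark}

\section{Proof of Theorem \ref{thm ito}}\label{sec ito}

Under (I) and (II) solutions exist on suitable stochastic bases, by the theorems
of Skorokhod and Krylov (see \cite[Chapter 2]{Kr}) and localization with the help
of $V$. By (III) and \cite{YW}, for each $(s,x)$ the equation
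$$
dy(r)=b(s+r,y(r))\,dr+\sigma(s+r,y(r))\,dw(r),\qquad y(0)=x,
$$
has a unique strong solution $y^{s,x}$. The next lemma is proved by the method of
Gy\"ongy and Krylov \cite{GK}.

\begin{lemma}\label{lem cont}
If $(s_n,x_n)\to(s,x)$ in $\bR_+\times D$, then $y^{s_n,x_n}\to y^{s,x}$ in
probability, locally uniformly in time.
\end{lemma}

\begin{proof}
Put $y_n=y^{s_n,x_n}$. The processes
$V(s_n+r,y_n(r))\exp(-\int_0^{s_n+r}M\,dt)$ are nonnegative supermartingales with
bounded initial values. So on a bounded time interval the $y_n$ stay in a compact
subset of $D$ with probability arbitrarily close to one, uniformly in $n$. Since
the coefficients are locally bounded, the triples $(y_n,y^{s,x},w)$ are tight.
Along a subsequence, Skorokhod's representation gives copies
$(\tilde y_n,\tilde y'_n,\tilde w_n)$ converging almost surely to some
$(\tilde y,\tilde y',\tilde w)$. The process $\tilde w$ is a Wiener process for
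the filtration of the limiting triple.

We claim that for $h=b,\sigma$ and any $T$
\begin{equation}\label{coef}
\int_0^T|h(s_n+r,\tilde y_n(r))-h(s+r,\tilde y(r))|^2\,dr\to0
\end{equation}
in probability. This is clear for jointly continuous $h$. In general it suffices
to work on the event that the paths stay in a domain $D'$ with compact closure in
$D$. If $h$ is continuous in $x$, approximate it by jointly continuous functions
in $L_2([0,T'],C(\bar D'))$, where $T'=T+\sup s_n$. In the nondegenerate case
approximate it in $L_{2d+2}([0,T']\times D')$ and use Krylov's estimate
\cite[Chapter 2]{Kr}. That estimate bounds the expected integral of a function
along $\tilde y_n$, up to the exit from $D'$, by its $L_{d+1}$-norm, uniformly in
$n$. It passes to $\tilde y$ by Fatou's lemma. This proves \eqref{coef}.

By \eqref{coef} the integrals in the equations converge, so $\tilde y$ is a
solution from $(s,x)$ driven by $\tilde w$. The same is true of $\tilde y'$. By
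(III) they coincide. Since every subsequence has a further subsequence of this
kind, the lemma is proved.
\end{proof}

Take $\bM=\bR_+\times D$ and $X_r((s,x),w)=(s+r,y^{s,x}(r))$. By
Lemmas \ref{lem cont} and \ref{lem version} we may assume that $X$ is a Borel
function of $(s,x)$ and $w|_{\bR_+}$.

Let $x(t)$, $t\ge\tau$, be a solution on any stochastic basis. Conditionally on
$(\tau,x(\tau))$, the pair $(x(\tau+\cdot),\theta_\tau w)$ is a solution from a
deterministic point. By uniqueness, almost surely
\begin{equation}\label{stop}
(\tau+r,x(\tau+r))=X_r((\tau,x(\tau)),\theta_\tau w),\qquad r\ge0 .
\end{equation}
In particular (i) of Assumption \ref{ass} holds. Condition (ii) is given by
Lemma \ref{lem cont}, and (iii) holds with $S=\bM$.

We apply Theorem \ref{thm wiener}. Using Remark \ref{rem side}, we require that
the first coordinate of every arc increase at unit speed. If $\sigma$ is constant,
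we also require that arcs satisfy the integral equation in (3). Both conditions
preserve (b)--(e), and both pass from arcs to chains. Let $\varphi_{s,t}(x,w)$ be
the second coordinate of $\varphi_{t-s}((s,x),\theta_sw)$, or $\partial$ if the
latter equals $\partial$. This is a Borel nonanticipating flow which solves
\eqref{sde} from every point and satisfies (3).

Since $(\tau,x(\tau))$ is independent of the increments of $w$ after $\tau$,
\eqref{stop} gives almost surely $x(t)=\varphi_{\tau,t}(x(\tau),w)$ for all
$t\ge\tau$. Together with \eqref{flow} this proves (1). To get (2), carry out the
same construction with $\bM=D$. The theorem is proved.

\section{Proof of Theorem \ref{thm borel}}\label{sec borel}

Set the coefficients equal to zero for $t<0$ and adjoin time as a coordinate, so
that the equation is autonomous on $\bM=\bR^{1+d}$. By Kallenberg's theorem
\cite{Ka}, weak existence and pathwise uniqueness from every point yield a Borel
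function $X(x,w)$ of $x$ and $w|_{\bR_+}$, such that every solution, with any
initial distribution, almost surely equals $X$ of its initial value and its Wiener
process. In particular \eqref{stop} holds. We repeat the proof of Theorem
\ref{thm wiener}, with the requirement on the time coordinate from Section
\ref{sec ito}. Continuity in probability was used there in three ways, and we
replace them in turn.

\emph{Right continuity of the martingales.} Fix a deterministic starting point
$x$, and fix $n,v,r,g$. By \eqref{splice}, the numerator and the denominator of
$m^n_{t,r+v}(x_t,g,w)$ are Borel functions of $t$ and of continuous adapted
processes. So they are optional. By \eqref{stop} and the strong Markov property of
$w$, at every stopping time with values in $[v,r+v)$ they equal the corresponding
conditional expectations in \eqref{bayes}. By the optional section theorem
\cite[Chapter IV]{DM} they are indistinguishable from continuous martingales. Thus
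Lemma \ref{lem doob} applies, and \eqref{average} and \eqref{bound} give
\begin{equation}\label{borelbound}
E\Delta^n_r(X(x,w),w)\le\varepsilon_n(x,r):=3\int_{-r}^1e_n(\eta(x,r,v))\,dv .
\end{equation}
We have $\varepsilon_n(x,r)\le3(r+1)$. By Lemma \ref{lem approx} and dominated
convergence, $\varepsilon_n(x,r)\to0$ for all $x$ and $r$.

\emph{Choice of the subsequence.} The Borel functions
$\varepsilon_n(x)=\int_0^\infty e^{-r}\varepsilon_n(x,r)\,dr$ are bounded
uniformly and tend to zero. Pass to a subsequence for which
$\sum_n\int\varepsilon_n\,d\mu<\infty$, and put
$S=\{x:\sum_n\varepsilon_n(x)<\infty\}$. Then $\mu(S)=1$. By \eqref{borelbound},
condition ($\alpha$) holds almost surely for $X(x)$, whatever $x$ is. For $x\in S$
we also have $\Delta^n_r(X(x,w),w)\to0$ for almost all $(r,w)$, so $X(x)$ is almost
surely an arc of infinite length. If the occupation measure of $X(x)$ is
absolutely continuous with respect to $\mu$, then $X_t(x)\in S$ almost surely for
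almost all $t$. Restarting at such times, as in Lemma \ref{lem arcs}(d), we reach
the same conclusion.

\emph{Measurability.} As a supremum of Borel functions over $t$, the function
$\Delta^n$ is universally measurable. Universal measurability is preserved by
compositions, countable operations and integration in $r$. Condition ($\alpha$)
determines the only possible link of length $u$ from $y$ as a universally
measurable function of $(y,w,u)$, through the Borel inverse of $\iota$ from
Lemma \ref{lem version}. Condition ($\beta$) for this path defines a universally
measurable set. Therefore $\Lambda$, $z$, $\ell$ and $\varphi$ are universally
measurable. This proves the first assertion of the theorem.

Under the continuum hypothesis we use Mokobodzki's medial limit \cite{Me} instead
of a subsequence. It is a positive linear functional $\med$ on bounded sequences
which extends the usual limit. Applied to a uniformly bounded sequence of
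universally measurable functions, it gives a universally measurable function, and
it commutes with integration against any probability measure.

Put $\Phi_r=\med\Phi^n_r$, coordinatewise, and replace $\lim$ by $\med$ in
($\beta$). For bounded $a_n\in\ell_2$ and $a\in\ell_2$ we have
$|\med a_n-a|\le\med|a_n-a|$. Also, $\med$ ignores any finite number of terms. So
parts (a), (b) and (e) of Lemma \ref{lem arcs} remain true, and the preceding
paragraph on measurability applies. Finally, by \eqref{borelbound},
$$
E\,\med\Delta^n_r(X(x,w),w)=\med E\Delta^n_r(X(x,w),w)=0
$$
for every $x$ and $r$. Hence $X(x)$ is almost surely an arc of infinite length for
every $x$. The theorem is proved.

\end{document}
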